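\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\f}{\varphi}
\newcommand{\vep}{\varepsilon}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\EcXo}{\mathcal{E}(X,\omega,m)}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\ind}{{\bf 1}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[The optimal modulus in the subsolution problem]{The optimal modulus of continuity in the subsolution problem for complex Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the measures dominated by the complex $m$-Hessian measure of a function with modulus of continuity $\kappa$. For every $2\le m\le n$ we show that the Dirichlet problem has a continuous solution for all of them if and only if $\int_0\kappa(t)\,dt/(t|\log t|)<\infty$. The same condition makes the solution in $\EcXo$ continuous on any compact K\"ahler manifold, and when it fails the solution can be unbounded. The main tool is a three circles inequality for $m$-subharmonic functions.
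\end{abstract}

\maketitle

\section{Introduction}
On a compact K\"ahler manifold $(X,\omega)$ the complex Hessian equation $H_m(u)=\mu$ has a solution in the class $\EcXo$ whenever $\mu$ has the right mass and does not charge $m$-polar sets \cite{LN15}. By the theorem of Dinew and Lu \cite{DL15} this solution is unique up to a constant. The next question is when it is bounded or continuous. A natural hypothesis is that $\mu$ is dominated by the Hessian measure of a function $\f$, a \emph{subsolution}, whose regularity is known. In a domain, a bounded subsolution gives a bounded solution \cite{Kol95,Ng13}. Ko{\l}odziej asked whether continuity is inherited in the same way, and whether boundedness is inherited on compact manifolds \cite[Questions 14 and 15]{DGZ16}.

Positive answers are known when $\f$ is regular enough. H\"older continuous subsolutions are treated in \cite{DDG14,Ng20,KN20b,BZ20}. For a general modulus of continuity $\kappa$, Ko{\l}odziej and Nguyen \cite{KN20a,KN20b} and Charabati and Zeriahi \cite{CZ} solved the Dirichlet problem in continuous functions under the conditions
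\begin{equation}\label{old}
\int_0\frac{\kappa(t)^{1/n}}{t|\log t|}\,dt<\infty\quad (m=n),\qquad
\int_0\frac{\kappa(t)^{1/m}}{t}\,dt<\infty\quad (m<n).
\end{equation}
See also \cite{Pre26} for recent work on continuous solvability. The large gap between the two conditions reflects the volume-capacity inequality, which is exponential for $m=n$ and only polynomial for $m<n$ \cite{DK14}.

In this paper we find the exact condition. It depends neither on $m$ nor on $n$. By a \emph{modulus} we mean a continuous, concave, increasing function $\kappa\not\equiv0$ on $[0,\infty)$ with $\kappa(0)=0$. We write $\f\in C^\kappa$ if $|\f(x)-\f(y)|\le C\kappa(d(x,y))$ for some $C$. The condition is
\begin{equation}\label{D}\tag{D}
\int_0^{1/2}\frac{\kappa(t)}{t|\log t|}\,dt<\infty .
\end{equation}

\begin{theorem}[Theorems \ref{thm: local} and \ref{thm: local example}]\label{theorem 1}
Let $2\le m\le n$, let $\Omega\Subset\C^n$ be strictly $m$-pseudoconvex and let $\kappa$ be a modulus. The following are equivalent.
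\begin{enumerate}[i)]
\item $\kappa$ satisfies \eqref{D}.
\item For every $\f\in\SH_m(\Omega)\cap C^\kappa(\overline\Omega)$ vanishing on $\partial\Omega$, every positive measure $\mu\le H_m(\f)$ and every $g\in C(\partial\Omega)$, there is $u\in\SH_m(\Omega)\cap C(\overline\Omega)$ with $H_m(u)=\mu$ and $u|_{\partial\Omega}=g$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Theorems \ref{thm: compact} and \ref{thm: compact example}]\label{theorem 2}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n\ge m\ge2$. Let $\f\in\SH_m(X,\omega)\cap C^\kappa(X)$, and let $u\in\EcXo$ satisfy $H_m(u)\le A\,H_m(\f)$ for some $A>0$. If $\kappa$ satisfies \eqref{D}, then $u$ is continuous. If it does not, then on a flat torus there are such $\f$ and $u$ with $u$ unbounded.
\end{theorem}

For example, a modulus behaving like $(\log\log(1/t))^{-a}$ is admissible exactly when $a>1$. For $m=n$, condition \eqref{old} requires $a>n$. For $m<n$ it allows no modulus of this kind, and on the much smaller scale $(\log(1/t))^{-a}$ it requires $a>m$. In particular, continuity of the subsolution alone does not suffice in either of Ko{\l}odziej's questions.

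We do not estimate $\mu$ by capacity. Instead we iterate on the mass of sublevel sets which are tilted by the subsolution, and this removes the exponent $1/n$ in \eqref{old}. To reach the doubly logarithmic scale when $m<n$ we prove a dichotomy (Theorem \ref{thm: circles}). At each point, either the means of an $m$-subharmonic function behave like those of a plurisubharmonic one, or a very small auxiliary function is strictly $m$-subharmonic. The idea of averaging a square and examining the rank of the averaged gradient comes from the Liouville theorem of Dinew and Ko{\l}odziej \cite{DK17}. The examples use nested tubes around graphs of lacunary polynomials, in the spirit of Wermer's construction \cite{We82}.

Section \ref{Prel} collects the standard tools. The three circles inequality is proved in Section \ref{Circ} and applied to continuity in Section \ref{Cont}. Section \ref{Constr} contains a construction in $\C^2$, from which the examples are derived in Section \ref{Ex}.

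\section{Preliminaries}\label{Prel}
Throughout, $2\le m\le n$, $dd^c=\frac i\pi\partial\bar\partial$ and $\beta=dd^c|z|^2$.

\subsection{$m$-subharmonic functions}
Let $\omega$ be a K\"ahler form near the closure of a domain $\Omega\Subset\C^n$. In Theorem \ref{theorem 1}, $\omega=\beta$. A real $(1,1)$-form $\alpha$ is $m$-positive, written $\alpha\succeq0$, if $\alpha^k\wedge\omega^{n-k}\ge0$ for $1\le k\le m$. These forms make up a convex cone containing the semipositive forms. We use two facts from linear algebra.
\begin{enumerate}[(L1)]
\item If $\alpha\ge0$ has $m$ eigenvalues which are at least $1$, then $\alpha\succeq c_n\omega$ with $c_n>0$. Indeed, semipositive forms of rank $m$ are interior points of the cone.
\item If $\alpha\succeq0$, then its trace on any complex subspace of dimension at least $n-m+1$ is nonnegative. This follows by wedging $\alpha\wedge\omega^{n-m}$ with $m-1$ suitable semipositive forms.
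\end{enumerate}

The class $\SH_m(\Omega)$ of $m$-subharmonic ($m$-sh) functions consists of the $\omega$-subharmonic $u$ with $dd^cu\succeq0$ weakly. Locally they are decreasing limits of smooth ones \cite{Pl13,LN15}. For bounded $u$ we put $H_m(u)=(dd^cu)^m\wedge\omega^{n-m}$. The Bedford-Taylor calculus, including integration by parts, holds for bounded $m$-sh functions \cite{Bl05,Ng13,LN15,KN23}. In particular, for such $u,v$ on a bounded open set $G$ we have the following.
\begin{enumerate}[(P1)]
\item On $\{u>v\}$ the function $\max(u,v)$ may be replaced by $u$ in any mixed Hessian measure. If $v\le u$, then $H_m(u)\ge\ind_{\{u=v\}}H_m(v)$.
\item If $\liminf(u-v)\ge0$ at $\partial G$, then for $0\le j\le m$
$$\int_{\{u<v\}}(dd^cu)^j\wedge(dd^cv)^{m-j}\wedge\omega^{n-m}\le\int_{\{u<v\}}H_m(u).$$
\item If $\liminf(u-v)\ge0$ at $\partial G$ and $H_m(u)\le H_m(v)$ on $\{u<v\}$, then $u\ge v$.
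\end{enumerate}

From now on $\Omega$ is strictly $m$-pseudoconvex: it has a smooth defining function $\rho$ with $dd^c\rho\succeq\omega$. If $\Phi$ is bounded and $m$-sh and $K\Subset\Omega$, then for $M>\sup\Phi$ and large $A$ the function
\begin{equation}\label{extend}
\max(\Phi-M,A\rho)
\end{equation}
vanishes on $\partial\Omega$ and equals $\Phi-M$ near $K$. It belongs to $C^\kappa$ if $\Phi$ does.

\begin{thm}[\cite{Kol95,Ng13,KN23}]\label{thm: subsolution}
Let $\nu\le H_m(\f)$, where $\f$ is bounded, $m$-sh and tends to $0$ at $\partial\Omega$. Then there is a unique bounded $m$-sh function $U_\nu$ tending to $0$ at $\partial\Omega$ with $H_m(U_\nu)=\nu$, and $\f\le U_\nu\le0$. If $\omega=\beta$, there is also a bounded solution with any prescribed continuous boundary values.
\end{thm}

By (P2), the set $\{U_\nu<s\rho\}$ has volume at most $Cs^{-m}\nu(\Omega)$. Hence, with $C$ depending on $\sup|\f|$,
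\begin{equation}\label{L1}
\|U_\nu\|_{L^1}\le C\nu(\Omega)^{1/(m+1)}.
\end{equation}

\subsection{$\omega$-$m$-subharmonic functions}
On a compact K\"ahler manifold, $u\in\SH_m(X,\omega)$ means that adding a local potential of $\omega$ to $u$ gives an $m$-sh function. Here $H_m(u)=(\omega+dd^cu)^m\wedge\omega^{n-m}$, and $\EcXo$ is the class of functions whose Hessian measure has full mass off $\{u=-\infty\}$. We use the existence and uniqueness theorems quoted in the introduction, and approximation from above by smooth functions \cite{LN15}. We also use that for $u\in\EcXo$ and bounded $v\in\SH_m(X,\omega)$,
\begin{equation}\label{domE}
H_m(v)\ge2H_m(u)\ \text{ on }\{u<v\}\quad\Longrightarrow\quad u\ge v .
\end{equation}
Indeed, the comparison principle shows that $H_m(u)$ does not charge $\{u<v\}$, and the domination principle applies \cite{LN15,DL15}.

\section{A three circles inequality}\label{Circ}
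Fix an open set $\Omega'\Subset\Omega$. Constants in this section depend only on $\Omega,\Omega',\omega$, and all radii are small. Let $\gamma$ be a smooth radial probability density supported in the unit ball of $\C^n$ and positive on $\{|y|\le1/2\}$. For $x\in\Omega'$ and $y\in T_x\Omega$, let $\Pi_y$ be parallel transport from $x$ to $\exp_xy$. Following Demailly \cite{De82}, for a function $F$ and a $(1,1)$-current $\alpha$ we set
$$F_r(x)=\int F(\exp_xry)\,\gamma(y)\,dy,\qquad [\alpha]_r(x)=\int(\Pi_{ry}^*\alpha)\,\gamma(y)\,dy .$$
Since $\Pi_y$ is unitary, $[\,\cdot\,]_r$ preserves $m$-positivity. Put
$$\osc(F,x,r)=\inf_{c}\ r^{-2n}\int_{B(x,r)}|F-c|\,\omega^n .$$

Call a differential operator on $T_x\Omega$ \emph{negligible} if it has only terms of order $j=1,2$, with smooth coefficients that are $O(|y|^j)$. Apply such an operator to $F\circ\exp_x$ and integrate against $r^{-2n}\gamma(y/r)$, possibly multiplied by a fixed polynomial in $y/r$. Integration by parts bounds the result by $C\osc(F,x,r)$. When $\omega=\beta$, no such operators appear below.

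\begin{lem}\label{lem: hessian}
For $F\in L^1_{\rm loc}$ we have $\big|dd^cF_r-[dd^cF]_r\big|(x)\le C\osc(F,x,r)$.
\end{lem}
\begin{proof}
We may assume that $F$ is smooth. Let $x_t=\exp_x(tv)$ with $|v|=1$, let $y_t$ be the parallel transport of $y$ along this geodesic, and put $\Gamma(t,y)=\exp_{x_t}y_t$. Then $F_r(x_t)=\int F(\Gamma(t,ry))\gamma(y)\,dy$. At $t=0$ the Jacobi equation gives $\partial_t\Gamma=\Pi_yv+O(|y|^2)$. Also $\nabla_t\partial_t\Gamma=O(|y|)$, since $\Gamma(t,0)$ is a geodesic. Thus $\partial_t^2(F\circ\Gamma)$ differs from $\nabla^2F(\Pi_yv,\Pi_yv)$ by a negligible operator applied to $F\circ\exp_x$. Add the resulting formulas for $v$ and $iv$. As $\omega$ is K\"ahler, this gives the statement.
\end{proof}

\begin{lem}\label{lem: average}
There is a constant $C$ such that for every $m$-sh function $h$ with $|h|\le1$,
$$h^{(\tau)}:=\frac1{|\log\tau|}\Big(\int_{\tau^2}^{\tau}h_r\,\frac{dr}r+C\rho\Big)$$
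is smooth and $m$-sh on $\Omega'$. It converges to $h$ pointwise as $\tau\to0$, and the set $\{h^{(\tau)}-h>\vep\}$ has volume at most $C\tau/\vep$.
\end{lem}
\begin{proof}
Near $\overline{\Omega'}$ write $h=H-\int G(\cdot,y)\,d\lambda(y)$, where $H$ is bounded and harmonic, $G$ is a Green function and $\lambda\ge0$ has compact support. Let $d=d(x,y)$. Since $h$ is bounded, $\int d^{2-2n}d\lambda(y)\le C$. The usual bounds on $G$ and its gradient give $\osc(G(\cdot,y),x,r)\le C\min(r^{2-2n},rd^{1-2n})$. Therefore $\int_0\osc(h,x,r)\,dr/r\le C$, and Lemma \ref{lem: hessian} shows that $h^{(\tau)}$ is $m$-sh. The same representation gives $h_r\to h$ pointwise. Finally, $\|h_r-h\|_{L^1(\Omega')}\le Cr$ because $\nabla h$ is locally bounded in $L^1$, and $\rho<0$. This gives the volume bound.
\end{proof}

If $h\le0$ is plurisubharmonic in $\C^n$, convexity of $h_r$ in $\log r$ gives $h_r\ge-C\|h\|_{L^1}|\log r|$. This fails for $m<n$. The next theorem shows that a similar bound can fail only where a small function is strictly $m$-sh.

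\begin{thm}\label{thm: circles}
Let $\sigma>0$ be small and $0<\tau\le\sigma/3$. Let $h$ be $m$-sh on $\Omega$, with $-1\le h\le0$ and $\|h\|_{L^1}\le\sigma^{2n+1}$. Then there is a smooth $m$-sh function $g$ on $\Omega'$, with $0\le g\le C\sigma$, such that at every point of $\Omega'$
$$\text{either}\quad dd^cg\succeq\omega\quad\text{or}\quad h^{(\tau)}\ge-C\big(\sqrt\sigma\,|\log\tau|+|\log\tau|^{-1}\big).$$
\end{thm}
\begin{proof}
We have $dd^c(1+h)^2\succeq2\,dh\wedge d^ch$. By Lemma \ref{lem: hessian}, for a suitable $C$ the function
$$g=\int_{\tau^2}^\sigma\big((1+h)^2\big)_{2r}\,dr+C\sigma(\rho-\inf\rho)$$
satisfies
$$dd^cg\succeq\Theta:=2\int_{\tau^2}^\sigma[dh\wedge d^ch]_{2r}\,dr\ge0 .$$

Suppose that $dd^cg\succeq\omega$ fails at $x$. By (L1) there is a complex subspace $V\subset T_x\Omega$ of dimension $n-m+1$ on which $\Theta\le C\omega$. Put
$$D(r)^2=r^{-2n}\int_{|y|<r}\big|(\Pi_y^*dh)|_V\big|^2dy.$$
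Then $\int_{\tau^2}^\sigma D^2\,dr\le C$, and hence $\int_{\tau^2}^\sigma D\,dr\le C\sqrt\sigma$.

Let $\hat h=h\circ\exp_x$, and let $A$ be its complex Hessian, as a distribution on the Hermitian space $T_x\Omega$. We have $d(\exp_x)_y=\Pi_y+O(|y|^2)$, and the Christoffel symbols in normal coordinates are $O(|y|)$. So, up to a negligible operator applied to $\hat h$, $A$ is the Hermitian form associated with $\Pi_y^*dd^ch$. Let $M(s)=h_r(x)$ with $r=e^s$. Since $\gamma$ is invariant under $y\mapsto e^{i\theta}y$,
$$M''(s)=4r^2\int A_{ry}(y,y)\,\gamma(y)\,dy .$$
Write $y=y'+y''$ with $y'\perp V$ and $y''\in V$, and split
$$A(y,y)=\big(A(y',y')+|y'|^2\tr_VA\big)+R .$$
The bracket is $|y'|^2$ times the trace of $A$ on $\C y'\oplus V$. By (L2) it contributes at least $-Cr^2$ to $M''$.

Every term of $R$ is a second derivative of $\hat h$ in which at least one derivative is along $V$. Integrate by parts in the other derivative. The contribution of $R$ is then at most
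$$Cr^{1-2n}\int_{|y|<r}\big|d\hat h|_V\big|\,dy\le Cr\,(D(r)+r)$$
in absolute value. Here we used the bound $r^{-2n}\int_{B(x,r)}|\nabla h|^2\le Cr^{-2}$ for bounded subharmonic functions. Thus $M''\ge-Cr(D(r)+r)$, and the negative part of $M''$ has integral at most $C\sqrt\sigma$ over $[2\log\tau,\log\sigma]$.

On $[\log\sigma-1,\log\sigma]$ we have $|M|\le C\sigma^{-2n}\|h\|_{L^1}\le C\sigma$. So $M'(s_1)\le C\sigma$ at some point $s_1$ of this interval. It follows that $M'\le C\sqrt\sigma$ on $[2\log\tau,s_1]$. Hence $h_r(x)\ge-C\sqrt\sigma|\log\tau|$ for $\tau^2\le r\le\tau$, which gives the second alternative.
\end{proof}

\section{Continuity of solutions}\label{Cont}
In this section $\kappa$ satisfies \eqref{D}. Both continuity theorems follow from the next estimate, in which $\omega$ is any K\"ahler form near $\overline\Omega$.

\begin{prop}\label{prop: small}
Let $\f\in\SH_m(\Omega)\cap C^\kappa(\overline\Omega)$ vanish on $\partial\Omega$. For every $\delta>0$ there is $a>0$ such that $U_\nu\ge-\delta$ whenever $\nu\le H_m(\f)$ and $\nu(\Omega)\le a$.
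\end{prop}
\begin{proof}
Assume $-1\le\f\le0$ and $\delta<1$. We show that $u=U_\nu$ satisfies $u\ge-6\delta$ if $\nu(\Omega)\le2^{-k_0}$. The large integer $k_0$ and all constants are independent of $\nu$. Let $\Omega'=\{\f<-\delta/2\}$, and recall that $u\ge\f$. For $k\ge k_0$ put
$$\alpha=\frac1{8(n+1)(m+1)},\qquad\sigma_k=2^{-4\alpha k},\qquad r_k=\exp(-2^{\alpha k}),\qquad\tau_k=r_k^{2m+1}.$$
Condition \eqref{D} says that $\sum\kappa(r_k)<\infty$. By Lemma \ref{lem: hessian}, $\tilde\f_k=\f_{r_k}+C\kappa(r_k)(\rho-1)$ is $m$-sh on $\Omega'$ for a suitable $C$, and
$$\f-\vep_k\le\tilde\f_k\le\f,\qquad H_m(\tilde\f_k)\le Cr_k^{-2m}\omega^n,\qquad \vep_k:=C'\kappa(r_k)+k^{-2}\le1.$$
Set $t_k=8(2/\delta)^{m-1}\vep_k$.

\medskip
\noindent{\bf Step 1}: The iteration. We construct bounded continuous functions $v_k\le-\delta$ on $\Omega'$ such that $v_k-\delta\f$ is $m$-sh and
\begin{equation}\label{mass}
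\nu(E_k)\le2^{-k},\qquad E_k:=\{u<v_k\}.
\end{equation}
Note that $E_k\subset\{\f\le-\delta\}\Subset\Omega'$. Start with $v_{k_0}=\delta\f-\delta$. Given $v_k$, let $h_k=U_{\ind_{E_k}\nu}$, so that $-1\le h_k\le0$. By (P3) and \eqref{L1},
\begin{equation}\label{hk}
u\ge v_k+h_k\ \text{ on }\Omega',\qquad\|h_k\|_{L^1}\le\sigma_k^{2n+1}.
\end{equation}
Define
$$\psi_k=\max\big(2\vep_k^{-1}h_k^{(\tau_k)},\tilde\f_k\big)\le0,\qquad w=v_k+2\psi_k-2\vep_k,\qquad v_{k+1}=w-t_k .$$

\medskip
\noindent{\bf Step 2}: Proof of \eqref{mass} for $k+1$. Let $u_1=\max(u,w)$, $u_2=\max(u,v_{k+1})$ and $\chi=(u_1-u_2)/t_k$. Then $0\le\chi\le1$, $\chi=1$ on $E_{k+1}$, and $\chi=0$ outside $G=\{u<w\}\subset E_k$. As in \cite{KN20a} we compare $H_m(\f)$ with $H_m(\tilde\f_k)$. Put
$$T=\sum_{j=0}^{m-1}(dd^c\f)^j\wedge(dd^c\tilde\f_k)^{m-1-j}\wedge\omega^{n-m}.$$
Integrating by parts,
\begin{equation}\label{split}
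\nu(E_{k+1})\le\int\chi H_m(\f)\le\int_GH_m(\tilde\f_k)+\int(\f-\tilde\f_k)\,dd^c\chi\wedge T .
\end{equation}

On the open set $F=\{h_k^{(\tau_k)}<-\vep_k\}$ we have $\psi_k=\tilde\f_k$. Hence, by (P2),
$$\int_{G\cap F}H_m(\tilde\f_k)\le2^{-m}\int_GH_m(w)\le\tfrac14\,2^{-k}.$$
On $G$ we have $h_k<-2\vep_k$ by \eqref{hk}, so $h_k^{(\tau_k)}-h_k>\vep_k$ on $G\setminus F$. Lemma \ref{lem: average} gives
$$\int_{G\setminus F}H_m(\tilde\f_k)\le Cr_k^{-2m}\tau_k/\vep_k\le Ck^2r_k\le\tfrac18\,2^{-k}.$$

By (P1), the measures $dd^c\chi\wedge T$ and $dd^c(u_1-u)\wedge T$ vanish on $\{u>w\}$. The second has total mass zero by Stokes' theorem. So the last term of \eqref{split} is at most
$$\frac{\vep_k}{t_k}\int_{\{u\le w\}}dd^cu_1\wedge T=\frac{\vep_k}{t_k}\int_{\{u\le w\}}dd^cu\wedge T .$$
The function $\tilde v=(v_k-\delta\f)+\frac\delta2(\f+\tilde\f_k)$ is $m$-sh and satisfies $w<\tilde v\le v_k$. By (P2),
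$$\int_{\{u\le w\}}dd^cu\wedge T\le\Big(\frac2\delta\Big)^{m-1}\int_{\{u<\tilde v\}}dd^cu\wedge(dd^c\tilde v)^{m-1}\wedge\omega^{n-m}\le\Big(\frac2\delta\Big)^{m-1}2^{-k}.$$
The last term of \eqref{split} is therefore at most $\frac18 2^{-k}$. Adding the three bounds gives $\nu(E_{k+1})\le2^{-k-1}$.

\medskip
\noindent{\bf Step 3}: Conclusion. Apply Theorem \ref{thm: circles} to $h_j,\sigma_j,\tau_j$. It gives smooth $m$-sh functions $0\le g_j\le C\sigma_j$ such that $dd^cg_j\succeq\omega$ on the open set
$$W_j=\{h_j^{(\tau_j)}<-C2^{-\alpha j}\}\subset\Omega'.$$
Outside $W_j$ we have $\psi_j\ge-Cj^22^{-\alpha j}$. Fix $k$ and let $W=\bigcup_{k_0\le j<k}W_j$. The series $\sum\vep_j$, $\sum t_j$ and $\sum j^22^{-\alpha j}$ converge. So, for large $k_0$,
\begin{equation}\label{offW}
v_k\ge-3\delta\quad\text{on }\Omega'\setminus W .
\end{equation}

Fix a smooth function $\hat\f$ with $|\f-\hat\f|\le\delta$, and a constant $B>0$ with $dd^c\hat\f\le B\omega$ on $\Omega'$. Put
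$$\Phi=\f+\Big(B\sum_{k_0\le j<k}g_j-\hat\f\Big).$$
For large $k_0$ we have $-\delta\le\Phi\le2\delta$. On $W$ the bracket is $m$-sh, so $H_m(\Phi+h_k)\ge H_m(\f)\ge H_m(u)$ there. Moreover $\liminf(u-h_k)\ge-3\delta$ at $\partial W$. At points of $\Omega'$ this follows from \eqref{hk}, \eqref{offW} and the continuity of $v_k$. At points of $\partial\Omega'$ it follows from $u\ge\f$. By (P3), $u\ge\Phi+h_k-5\delta$ on $W$.

Together with \eqref{hk} and \eqref{offW}, this gives $u\ge h_k-6\delta$ on $\Omega$. Since $h_k\to0$ in $L^1$, we get $u\ge-6\delta$ almost everywhere, and hence everywhere.
\end{proof}

\begin{thm}\label{thm: local}
In Theorem \ref{theorem 1}, i) implies ii).
\end{thm}
\begin{proof}
Let $u$ be the bounded solution given by Theorem \ref{thm: subsolution}. After scaling, $|u|\le1$. Fix $\delta>0$. Since $u$ has continuous boundary values, there are arbitrarily large $\Omega'\Subset\Omega$ such that $u^{(\tau)}\le u+\delta$ near $\partial\Omega'$ for small $\tau$. Let $E=\{u<u^{(\tau)}-\delta\}\subset\Omega'$. By pointwise convergence, $\mu(E)\to0$ as $\tau\to0$. By (P3) and Proposition \ref{prop: small}, for all small $\tau$,
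$$u\ge u^{(\tau)}-\delta+U_{\ind_E\mu}\ge u^{(\tau)}-2\delta\quad\text{on }\Omega'.$$
Hence $\liminf_{y\to x}u(y)\ge u^{(\tau)}(x)-2\delta$. Letting $\tau\to0$ and then $\delta\to0$ shows that $u$ is lower semicontinuous, and so continuous.
\end{proof}

\begin{thm}\label{thm: compact}
Let $\f\in\SH_m(X,\omega)\cap C^\kappa(X)$ and $u\in\EcXo$. If $\mu:=H_m(u)\le A\,H_m(\f)$, then $u$ is continuous.
\end{thm}
\begin{proof}
Fix $\Lambda>0$. We claim that if $\mu(E)$ is small enough, there is $\Psi\in\SH_m(X,\omega)$ with $-1\le\Psi\le0$ and $H_m(\Psi)\ge\Lambda\ind_E\mu$.

Choose coordinate balls $B_l'\Subset B_l$, $1\le l\le p$, such that the $B'_l$ cover $X$. Choose cutoff functions $0\le\chi_l\le1$ supported in $B_l$ and equal to $1$ near $\overline{B'_l}$. Take $0<c<1/2$ with $\omega+3c\,dd^c\chi_l\ge0$. Let $h_l$ be the solution in $B_l$ with zero boundary values and measure $p^m\Lambda\ind_{E\cap B_l'}\mu$. By \eqref{extend} and Proposition \ref{prop: small}, $h_l\ge-c$ if $\mu(E)$ is small. The function $\max(h_l+3c(\chi_l-1),-2c)$, extended by $-2c$, belongs to $\SH_m(X,\omega)$ and equals $h_l$ on $B_l'$. The average of these $p$ functions proves the claim.

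Take $E=\{u<-s\}$ with $s$ large, and $\Lambda=2$. By \eqref{domE}, $u\ge\Psi-s$, so $u$ is bounded. Now let $u_j\in\SH_m(X,\omega)$ be smooth and decrease to $u$, with $|u_j|\le M$. Given $0<\delta<1$, take $E=\{u<u_j-\delta\}$ with $j$ large, and $\Lambda=2\delta^{-m}$. The function $v=(1-\delta)u_j+\delta\Psi-\delta(M+1)$ satisfies $v\le u_j-\delta$. So \eqref{domE} gives $u\ge v\ge u_j-2\delta(M+1)$, and $u_j\to u$ uniformly.
\end{proof}

\section{A construction in $\C^2$}\label{Constr}
In the rest of the paper $\kappa$ does not satisfy \eqref{D}. We construct a very small perturbation of a quadratic function whose Monge-Amp\`ere measure forces a drop of definite size.

\begin{prop}\label{prop: block}
There is an absolute constant $C_0\ge1$ with the following property. For every $T>0$ and $0<r<1/4$ there exist a polynomial $p$, an open set $\Uc$ with
$$0\in\Uc\subset\Tc:=\{|z_1|<r,\ |z_2-p(z_1)|<1/4\},$$
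a positive measure $\mu$ on $\Uc$, and a function $w$ with compact support in $\Tc$, such that:
\begin{enumerate}[a)]
\item $|w|\le r$ and $|w(z)-w(z')|\le C_0\kappa(|z-z'|)$ on $\C^2$;
\item $C_0|z|^2+w$ is plurisubharmonic (psh) and $(dd^c(C_0|z|^2+w))^2\ge\mu$;
\item there is a pluriharmonic function $\ell\ge|z_2|^2$ on $\Uc$ with $\ell(0)=5T$;
\item if $v\le0$ is bounded and psh on $\Uc$ and $(dd^cv)^2\ge\mu$ on $\{v>-2T\}$, then $v(0)\le-T/4$.
\end{enumerate}
\end{prop}

The measure will live on tori lying over many disjoint annuli. Each torus forces a small drop of $v$, and these drops add up. The corresponding terms of $w$ are active on disjoint sets, so they do not add up.

\begin{proof}
Statements about large indices hold once a lower bound $i_0$ is large in terms of $T,r,\kappa$. Constants $C$ are absolute unless indicated. Put $Q=100$ and
$$N_i=2^i,\quad E_i=Q^{N_i},\quad L_i=E_i^{30},\quad\eta_i=E_i^{-15},\quad\delta_i=e^{-3L_i},\quad d_i=\kappa(\delta_i)-\kappa(\delta_{i+1}).$$
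The substitution $s=\log\log(1/t)$ in \eqref{D} gives $\sum2^i\kappa(\delta_i)=\infty$. Changing the order of summation gives $\sum2^id_i=\infty$. So there are a finite set $I$ of integers $i\ge i_0$ and numbers $T_i$ with
$$i^{-2}\le T_i\le 2^id_i,\qquad T\le\sum_{i\in I}T_i\le2T .$$
Indices $i,j$ below belong to $I$. Let $\iota=\min I$, and let $i^+$ denote the successor of $i$ in $I$. Set
$$t_i=T_i+2\sum_{j>i}T_j,\qquad\vep_i=T_i/N_i,\qquad\tau_i=t_i/N_i .$$
Then $\vep_i\le d_i$, $\tau_i\le4Ti^2\vep_i$, and $\vep_j\le\tau_j\le\tau_i$ for $j\ge i$.

\medskip
\noindent{\bf Step 1}: Lacunary polynomials. Let $J_i=\{2N_i+1,\dots,3N_i\}$ and
$$p_i(\xi)=\sqrt{\tau_i}\sum_{k=1}^{N_i}\xi^{Q^k}+\sqrt{\vep_i}\sum_{k\in J_i}\xi^{Q^k}=:\sum_kc_k\xi^{n_k},\qquad n_k=Q^k .$$
Its degree is $E_i^3$. Write $y_k(\xi)=-Q^k\log|\xi|$. For each $k$ occurring in $p_i$,
\begin{equation}\label{deriv}
|\xi p_i'(\xi)|\ge c_kQ^k/10\quad\text{when }\ 1/4\le y_k(\xi)\le2 .
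\end{equation}
Indeed, after division by $c_kQ^k$ the $k$-th term is at least $e^{-2}$. The lower terms sum to at most $1/99+2Q^{-N_i}\sqrt{\tau_i/\vep_i}$, and the higher ones to at most $\sum_{l\ge1}Q^le^{-Q^l/4}$.

Let $H_i=2\,{\rm Re}\sum_{l<k}c_kc_l\xi^{n_k-n_l}$ and $b_i=|p_i|^2-H_i$. For $s=|\xi|\le1$,
$$b_i=\sum_kc_k^2s^{2n_k}-2\,{\rm Re}\sum_{l<k}c_kc_l\xi^{n_k-n_l}(1-s^{2n_l}).$$
Use $1-s^{2n_l}\le2n_l(1-s)$ and $\sum_{l<k}n_l\le n_k$. The last sum in the formula is then bounded by $C\tau_i\sum n_k(1-s)s^{n_k/2}\le C\tau_i$. Similarly,
\begin{equation}\label{gradb}
|\nabla b_i|\le C\tau_i\sum_k\big(n_k+n_k^2(1-s)\big)s^{n_k/2}\le\frac{C\tau_i}{1+E_i^{-3}-s^2}.
\end{equation}
Let $D_i$ be the disc $\{y_{N_i}>2\}$. It follows that on the closed unit disc
\begin{equation}\label{clock}
b_i\le t_i+T_i+C\tau_i,\qquad\text{and}\qquad b_i\ge t_i-C\tau_i\ \text{ outside }D_i .
\end{equation}

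\medskip
\noindent{\bf Step 2}: The measure. Define polynomials on $\C^2$, all vanishing at $0$, by
$$\xi_\iota=2z_1/r,\qquad\zeta_i=\frac{z_2-p_i(\xi_i)}{\eta_i},\qquad\xi_{i^+}=e^{L_i}\zeta_i .$$
By induction, the maps $F_i=(\xi_i,\zeta_i)$ have finite fibres. Put
$$\Uc_i=\{|\zeta_i|<1,\ |\xi_j|<1\text{ for }j\le i\},\qquad\Uc=\Uc_\iota,\qquad p(z_1)=p_\iota(2z_1/r).$$
Then $\Uc_{i^+}\subset\Uc_i\cap\{|\zeta_i|<e^{-L_i}\}$.

Let $\phi_i$ be the convex piecewise linear function which is constant near $-\infty$, vanishes at $0$, and whose slope jumps to $\vep_iQ^k$ at the point $-Q^{-k}$, for $k\in J_i$. Set
$$U_i(\xi,\zeta)=\phi_i\big(\max(\log|\xi|,L_i^{-1}\log|\zeta|)\big),\qquad g_i=-\min U_i\in[T_i/2,T_i].$$
This psh function vanishes on the boundary of the unit bidisc. It equals $-g_i$ on $D_i\times\{|\zeta|<e^{-L_i}\}$.

For a piecewise linear convex function of $(\log|\xi|,\log|\zeta|)$, each vertex contributes to the Monge-Amp\`ere measure the Haar probability of the corresponding torus, times twice the area of the subdifferential. So $(dd^cU_i)^2$ is carried by the tori
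$$\Sigma_{i,k}=\{y_k(\xi)=1,\ y_k(\zeta)=L_i\},\qquad k\in J_i,$$
with masses at most $\vep_i^2Q^{2k}/L_i$. The function
$$q_{i,k}=\vep_i\max\big(-y_k(\zeta)/L_i,\ -1+2|y_k(\xi)-1|\big)$$
is psh near $\Sigma_{i,k}$ and has mass $4\vep_i^2Q^{2k}/L_i$ on it. Thus $(dd^cU_i)^2\le(dd^cq_{i,k})^2$ near $\Sigma_{i,k}$. This inequality survives composition with $F_i$, since bounded psh functions put no mass on the critical set. Define
$$\mu=\sum_i\mu_i,\qquad\mu_i=\ind_{\Uc_i\cap\{\xi_j\in D_j\text{ for all }j<i\}}\,(dd^c(U_i\circ F_i))^2 .$$

\medskip
\noindent{\bf Step 3}: The subsolution. Let $\theta(y)=(1-2|y-1|)_+^2$, so that $\theta''\le8$ as a distribution. Let $0\le\chi\le1$ be smooth, with $\chi=0$ on $(-\infty,1/2]$ and $\chi=1$ on $[2,\infty]$. For $k\in J_i$ put
$$\Theta_{i,k}=\min\big(\theta(y_k(\xi_i)),\ \chi(y_{N_j}(\xi_j))\ (j<i)\big),\qquad w_{i,k}=\vep_i\max\big(-y_k(\zeta_i)/L_i,\ -\Theta_{i,k}\big).$$
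The supports of the $\Theta_{i,k}$ are pairwise disjoint. Off the support of $\Theta_{i,k}$, and also where $|\zeta_i|>1$, the function $w_{i,k}$ is a positive multiple of $\log^+|\zeta_i|$. On that support, $|\zeta_j|<1$ for all $j<i$.

Let $P=|z_2|^2+\sum_i\eta_i^2\log(1+|\zeta_i|^2)$. Since $p_j(\xi_j)=z_2-\eta_j\zeta_j$, we have $dd^c|p_j(\xi_j)|^2\le50\,dd^cP$ on $\{|\zeta_j|<2\}$. Together with \eqref{deriv} and $\vep_i\le\tau_j$, this gives an absolute constant $C_1\ge1$ such that
\begin{itemize}
\item $C_1P-\vep_i\theta(y_k(\xi_i))$ is psh on $\{|\zeta_i|<2\}$, for $k\in J_i$;
\item $C_1P-\vep_i\chi(y_{N_j}(\xi_j))$ is psh on $\{|\zeta_j|<2\}$, for $j<i$.
\end{itemize}
Near any point, at most one $w_{i,k}$ is not already psh. For that one, $C_1P+w_{i,k}$ is locally a maximum of psh functions. Hence, with
$$f=\sum_if_i,\qquad f_i=C_1\eta_i^2\log(1+|\zeta_i|^2)+\sum_{k\in J_i}w_{i,k},$$
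the function $C_1|z_2|^2+f$ is psh on $\C^2$.

Consider a point of $F_i^{-1}(\Sigma_{i,k})$ at which $\xi_j\in D_j$ for all $j<i$. Near it $w_{i,k}\ge q_{i,k}\circ F_i$, with equality on $F_i^{-1}(\Sigma_{i,k})$, and all the other terms are psh. By (P1) and Step 2, $(dd^c(C_1|z_2|^2+f))^2\ge\mu_i$. The $\mu_i$ are carried by disjoint sets, so the same bound holds with $\mu$.

\medskip
\noindent{\bf Step 4}: Proof of a) and b). Write $E=E_\iota$ and
$$\Tc'=\{|\xi_\iota|<1+E^{-3},\ |z_2-p_\iota(\xi_\iota)|<1/4\}\subset\Tc .$$
On $\Tc'$ we have $|z_2|\le E$. Since $E_{i^+}\ge E_i^2$ and $\deg p_i=E_i^3$, induction gives on $\Tc'$
$$|\xi_i|+|\nabla\xi_i|\le\exp(2E_i^{15}),\qquad2+|\zeta_i|+|\nabla\zeta_i|\le\exp(E_i^{19}).$$
Let $f^0_i$ and $f^0$ be the psh functions obtained from $f_i$ and $f$ by replacing every $\Theta_{i,k}$ by $0$. Then $f=f^0$ outside $\Uc$. On $\Tc'$ the bounds above give
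$$0\le f_i^0\le\vep_iE_i^{-7},\qquad0\le f^0\le E^{-7},\qquad|f_i|\le\vep_i .$$
The term $\log|\zeta_i|$ enters $w_{i,k}$ only where $|\zeta_i|\ge e^{-L_i}$. So the gradients of $f_i$ and $f_i^0$ on $\Tc'$ are at most $e^{2L_i}\le2^{-i}\vep_i/\delta_i$.

Let $0\le\lambda\le1$ be smooth, with $\lambda=1$ on $(-\infty,1/3]$ and $\lambda=0$ on $[2/3,\infty)$. Put
$$\psi=-2E^{-7}\,\lambda\big(E^3(|\xi_\iota|-1)\big)\,\lambda\big(4|z_2-p_\iota(\xi_\iota)|\big).$$
Then $\|\psi\|_{C^2}\le C(T,r)/E$ and $\psi=-2E^{-7}$ near $\overline\Uc$. The support of $\psi$ is at distance at least $E^{-4}$ from $\partial\Tc'$. Define
$$w=f-f^0+\max\big(f^0-\tfrac32E^{-7},\psi\big)\ \text{ on }\Tc',\qquad w=0\ \text{ elsewhere}.$$
This function vanishes outside the support of $\psi$. Near $\overline\Uc$ it equals $f-\frac32E^{-7}$, and on $\Tc'\setminus\overline\Uc$ it is the maximum of $\psi$ and a psh function. This proves b) for any $C_0\ge C_1$.

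We have $|w|\le C\sum\vep_i\le C\kappa(\delta_\iota)\le r$. This also gives the continuity estimate when $t=|z-z'|\ge\delta_\iota$. If $t<\delta_\iota$, then either $w(z)=w(z')=0$ or the segment $[z,z']$ lies in $\Tc'$. In the second case, concavity of $\kappa$ gives
$$|f(z)-f(z')|\le\sum_{\delta_i<t}2d_i+\sum_{\delta_i\ge t}2^{-i}\kappa(\delta_i)\frac t{\delta_i}\le3\kappa(t).$$
The same bound holds for $f^0$, and also for $\psi$, whose gradient is small. This proves a).

\medskip
\noindent{\bf Step 5}: Proof of c) and d). On $\Uc_i$ we have $|p_i(\xi_i)|\le E_i$. By \eqref{clock} and $t_\iota+T_\iota\le4T$, the function $\ell=H_\iota(\xi_\iota)+5T$ satisfies c).

For each $i<\max I$ we next construct a bounded psh function $S_i\le0$ on $\Uc_{i^+}$ such that
\begin{equation}\label{S}
S_i\le-1\ \text{ where }\xi_i\notin D_i,\qquad S_i(0)\ge-C(T)\,i^42^{-i}.
\end{equation}
Let $j=i^+$, and regard $p_i,b_i,H_i,p_j,b_j,H_j$ as functions on $\Uc_j$. There $\Delta=p_i-p_j=\eta_j\zeta_j-\eta_i\zeta_i$ satisfies $|\Delta|\le2\eta_i$. Consider the pluriharmonic function
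$$M=H_j-H_i=b_i-b_j-e,\qquad e=|p_i|^2-|p_j|^2=O(E_i\eta_i).$$
It vanishes at $0$. Since $t_i-t_j-T_j=T_i\ge i^{-2}$, \eqref{clock} gives $M\ge T_i/2$ where $\xi_i\notin D_i$.

By \eqref{gradb} and the identity $\partial e=\bar p_i\,d\Delta+\bar\Delta\,dp_j$, we have $dd^cM^2=2\,dM\wedge d^cM\le dd^cR$ for
$$R=C\Big(E_i^2|\Delta|^2+\eta_i^2|p_j|^2-\sum_{l\in\{i,j\}}\tau_l^2\log(1+E_l^{-3}-|\xi_l|^2)\Big).$$
Because $\tau_l^2\log E_l\le CT^22^{-l}$, the oscillation of $R$ on $\Uc_j$ is at most $C(T)2^{-i}$. So $S_i=4T_i^{-2}(R-\sup R-M^2)$ satisfies \eqref{S}.

Now let $v$ be as in d). Put $G_i=\sum_{j<i}g_j$ and $v_i=v+2T\sum_{j<i}S_j$ on $\Uc_i$. Note that $G_i+g_i\le2T$. We prove by induction that
\begin{equation}\label{ind}
v_i\le U_i\circ F_i-G_i\quad\text{on }\Uc_i .
\end{equation}

First, $v_i\le-G_i$ on $\Uc_i$. This is clear for $i=\iota$. If $i=j^+$, it follows from \eqref{ind} for $j$ where $\xi_j\in D_j$, and from \eqref{S} elsewhere.

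At a point where \eqref{ind} fails we have $v_i>-2T$. So $v>-2T$ there, and $\xi_j\in D_j$ for all $j<i$. On the set of such points, therefore,
$$(dd^cv_i)^2\ge(dd^cv)^2\ge\mu_i=(dd^c(U_i\circ F_i))^2 .$$
At boundary points of $\Uc_i$ with $|\xi_i|=1$ or $|\zeta_i|=1$, the function $U_i\circ F_i$ tends to $0$. At any other boundary point $|\xi_j|=1$ for some $j<i$, and $v_i\le-2T$ nearby. Hence (P3) yields \eqref{ind}.

Evaluating \eqref{ind} at $0$ for the last index gives
$$v(0)\le-\sum_ig_i-2T\sum_iS_i(0)\le-T/2+T/4 .\qedhere$$
\end{proof}

\section{Examples}\label{Ex}
Suppose we are given points $a_\nu=(a_\nu^1,a_\nu^2)\in\C^2$, numbers $T_\nu>0$, and radii $r_\nu\to0$ such that the discs $\{|z_1-a^1_\nu|<r_\nu\}$ are disjoint. Let $w_\nu,\mu_\nu,\Uc_\nu,\ell_\nu$ be the objects of Proposition \ref{prop: block} for $(T_\nu,r_\nu)$, translated to $a_\nu$. Since the supports are disjoint, $w=\sum w_\nu$ belongs to $C^\kappa$, the function $C_0|z|^2+w$ is psh, and its Monge-Amp\`ere measure dominates $\sum\mu_\nu$.

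\begin{thm}\label{thm: local example}
If \eqref{D} fails, then ii) in Theorem \ref{theorem 1} fails, even for $g=0$ and a compactly supported measure.
\end{thm}
\begin{proof}
Write $z=(z',z'',z''')\in\C^2\times\C^{m-2}\times\C^{n-m}$, omitting factors of dimension zero. We may assume that $\Omega$ contains $\{|z|\le2s\}$ for some $s>0$. Let $R\ll s$.

Take a compact nowhere dense set $F\subset\{|z_1|<R/8\}$ of positive area. Choose $a_\nu$ with $|a_\nu^1|,|a_\nu^2|<R/4$ and distinct $a^1_\nu\notin F$, so that the set of limit points of $(a_\nu)$ is $F\times\{|z_2|\le R/8\}$. Choose $r_\nu\le R^2$ so that the discs are disjoint, and let $T_\nu=T=R^2/100$.

On the ball $B=\{|z'|<2R\}$, let $V_j$ be the bounded psh function with zero boundary values and
$$(dd^cV_j)^2=\ind_{\{|z'|<3R/2\}}\sum_{\nu\ge j}\mu_\nu .$$
Comparison with $C_0|z'|^2+w$ gives $V_j\ge-C_2R^2$, with $C_2$ absolute. For $\nu\ge j$, consider
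$$v=\max(V_j-3T\ell_\nu/R^2,-2T)\quad\text{on }\Uc_\nu\cap\{|z_2-a_\nu^2|<R\}.$$
By c) it extends by $-2T$ to a psh function on $\Uc_\nu$, and d) applies to it. Hence
$$V_j(a_\nu)\le-T/4+15T^2/R^2=-R^2/1000 .$$

Let $D=B\times\{|z''|^2<C_2R^2\}\times\{|z'''|<s\}$ and $Y_j=V_j(z')+|z''|^2$. Put $\lambda_j=\ind_DH_m(Y_j)$. This is a constant times the product of $(dd^cV_j)^2$ and Lebesgue measure. So $\lambda_j\le H_m(C_0|z|^2+w(z'))$ and $\lambda_j(\Omega)\to0$. By \eqref{extend}, $\lambda_j$ has a subsolution in $C^\kappa(\overline\Omega)$ vanishing on $\partial\Omega$. Let $u_j=U_{\lambda_j}$.

By (L1), $K(|z'|^2+|z''|^2)-|z'''|^2$ is $m$-sh for some $K=K(n)$. With $b=C_2R^2/s^2$, the function
$$u_j+bK\big(|z'|^2+|z''|^2-(4+C_2)R^2\big)-b|z'''|^2$$
is $m$-sh on $D$. Its Hessian measure is at least $H_m(Y_j)$, and it does not exceed $Y_j$ at $\partial D$. By (P3) it does not exceed $Y_j$ on $D$. So for $\nu\ge j$,
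$$u_j(a_\nu,z'',z''')\le-R^2/1000+|z''|^2+b|z'''|^2+C(n)R^4/s^2 .$$
For small $R$, the right side is at most $-R^2/2000$ when $(z'',z''')$ lies in a fixed small ball.

If $u_j$ is continuous, it follows that $u_j\le-R^2/2000$ on a set of positive volume which does not depend on $j$. By \eqref{L1} this is impossible for large $j$. Since bounded solutions are unique, the problem for $\lambda_j$ has no continuous solution.
\end{proof}

\begin{thm}\label{thm: compact example}
Let $X=(\C/\mathbb Z[i])^n$ and $\omega=\beta$. If \eqref{D} fails, there are $\f\in\SH_m(X,\omega)\cap C^\kappa(X)$ and an unbounded $u\in\EcXo$ with $H_m(u)\le A\,H_m(\f)$ for some $A$.
\end{thm}
\begin{proof}
Take $T_\nu=\nu$ and disjoint discs inside a fundamental square. Each tube $\Tc$ projects injectively to the two-dimensional torus, so we may regard $w$ and the $\mu_\nu$ as defined there. Let $\f=w(z_1,z_2)/(2C_0)$. Then $\omega+dd^c\f\ge\omega/2$ and
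$$H_m(\f)\ge c\Big(\omega^n+\sum_\nu\mu_\nu\otimes dV\Big),$$
where $c>0$ and $dV$ is Lebesgue measure in the last $n-2$ variables. Given $\Lambda>0$, choose $j$ large and $c'\ge0$ so that
$$\lambda=\Lambda\sum_{\nu\ge j}\mu_\nu\otimes dV+c'\omega^n$$
has mass $\int_X\omega^n$. It is dominated by a multiple of $H_m(\f)$. Let $u\in\EcXo$ solve $H_m(u)=\lambda$, with $u\le0$. By the uniqueness theorem of \cite{DL15}, $u$ depends only on $z'=(z_1,z_2)$. Suppose that $u$ is bounded.

Let $e_l=\binom{n-2}{m-l}$ for $l=0,1,2$. If $(x_1,x_2,1,\dots,1)$ are the eigenvalues of an $m$-positive form, their $m$-th symmetric function is $e_2x_1x_2+e_1(x_1+x_2)+e_0$. Its partial derivatives are nonnegative, so $x_1,x_2\ge-e_1/e_2$. Since $e_1^2\ge e_0e_2$, it is at most $e_2(x_1+e_1/e_2)(x_2+e_1/e_2)$.

Apply this to the convolutions of $u$ and pass to the limit. With $b=1+e_1/e_2$, we find that $u+b|z'|^2$ is psh on $\C^2$, and that its Monge-Amp\`ere measure is at least $c_{n,m}\Lambda\mu_\nu$ for $\nu\ge j$. Choose $\Lambda$ so that $c_{n,m}\Lambda=(24b)^2$. Then d) applies on $\Uc_\nu$ to
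$$v=\frac{u+b(|z'-a_\nu|^2-1-\ell_\nu)}{24b}\le0 .$$
It gives $u(a_\nu)\le b(1-\nu)$ for all $\nu\ge j$, a contradiction.
\end{proof}

\begin{rem}
The last example uses the flat structure of the torus. We have not determined whether the failure of \eqref{D} leads to unbounded solutions on every compact K\"ahler manifold of dimension at least two.
\end{rem}

\end{document}
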